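\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title[Change of scale and a question of Ruzsa]{A change of scale for sets of integers, with an application to a question of Ruzsa}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ruzsa asked whether the largest density of a subset of $\{1,\dots,N\}$ with no solution to a given linear equation tends to a limit as $N\to\infty$.

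We show that it does. The same holds for every finite family of systems of linear equations, homogeneous or not, with no restriction on their complexity.

This follows from a more general result. Given a colouring of one long interval, there is a colouring of any other long interval in which finitely many prescribed linear configurations occur with almost the same frequencies. The proof combines the arithmetic regularity method with the Tarski--Seidenberg theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Green's arithmetic regularity lemma \cite{Gre} replaces an arbitrary set by a model of bounded complexity which predicts the number of solutions to a linear equation in the set. Green used it to prove a removal lemma for one equation, and conjectured an extension to systems. This was proved by Kr\'al', Serra and Vena \cite{KSV} and by Shapira \cite{Sha}. Write $[N]=\{1,\dots,N\}$.

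\begin{proposition}[Removal lemma]\label{removal}
Let $M$ be a nonzero integer matrix with $t$ columns, let $b$ be an integer vector, and put $D=t-\operatorname{rank}M$. For every $\kappa>0$ there is $\delta>0$ such that the following holds for large $N$. If $A\subseteq[N]$ and $Mx=b$ has at most $\delta N^D$ solutions $x\in A^t$, then all of them can be destroyed by deleting at most $\kappa N$ elements of $A$.
\end{proposition}

The cited papers work over a finite field. To obtain this statement, reduce modulo a prime between $CN$ and $2CN$, where $C=C(M,b)$ is large.

Let $\cL$ be a finite family of systems $Mx=b$ as above. A set $A$ is \emph{$\cL$-free} if no system in $\cL$ has a solution with all its entries in $A$. Let $r_\cL(N)$ be the size of the largest $\cL$-free subset of $[N]$. For $x+y=z$ this is $\lceil N/2\rceil$, but in general extremal sets mix congruence conditions with conditions on size. Since the equations need not be translation invariant, the usual subadditivity argument is not available. Ruzsa \cite{Ruz} asked the following.

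\begin{question}\label{ruzsa}
Let $\cL$ consist of one linear equation. Does $r_\cL(N)/N$ converge?
\end{question}

The limit has been computed for particular equations, such as $x+y=kz$ \cite{CG,BHKLS}. Graham, Spencer and Witsenhausen \cite{GSW} treated sets containing no dilate of a fixed finite set. The closest general results concern cyclic groups. Croot \cite{Cro} proved that the least proportion of three-term progressions in a subset of $\Z/p\Z$ of given density converges as $p\to\infty$. Candela and Sisask answered the analogue of Question \ref{ruzsa} in $\Z/p\Z$ \cite{CS1}, and went on to study systems of finite complexity in cyclic groups \cite{CS2}. We know of no earlier general answer for intervals.

\begin{theorem}\label{main}
For every finite family $\cL$ of systems of linear equations with integer coefficients, $r_\cL(N)/N$ converges as $N\to\infty$. In particular, the answer to Question \ref{ruzsa} is yes.
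\end{theorem}

The theorem includes families such as $\{x+y=3z,\ y=2x,\ y=3x+1\}$, to which no Gowers norm applies directly. It fails for infinite families (\S\ref{sec10}).

We deduce it from a statement about colourings. A \emph{form} is a nonconstant affine map $\psi:\Z^D\to\Z$. We extend it to $\R^D$ and write $\dot\psi$ for its linear part. Two forms are \emph{parallel} if their linear parts are proportional.

\begin{definition}\label{config}
A \emph{configuration} in $r$ colours is a triple $\cC=(\Psi,K,c)$, where $\Psi=(\psi_1,\dots,\psi_t)$ is a tuple of forms on some $\Z^D$, the set $K\subseteq\R^D$ is bounded and convex, and $c\in[r]^t$. Its frequency at scale $N$ in a colouring $\chi:\Z\to[r]$ is
\[
T_N(\cC;\chi)=N^{-D}\,\#\{n\in\Z^D\cap NK:\ \chi(\psi_i(n))=c_i\text{ for all }i\}.
\]
We say that $\cC$ has \emph{finite complexity} if no two of its forms are parallel.
\end{definition}

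\begin{theorem}[Change of scale]\label{scale}
Fix a finite family of configurations in $r$ colours, and let $\epsilon>0$. There is $N_0$ with the following property. If $N,N'\ge N_0$ and $\chi:\Z\to[r]$ is any colouring, then there is a colouring $\chi':\Z\to[r]$ such that
\[
|T_{N'}(\cC;\chi')-T_N(\cC;\chi)|\le\epsilon
\]
for every $\cC$ in the family.
\end{theorem}

Here is a second consequence. For $k=3$ and $r=2$, the first constant is the subject of a problem of Graham; see \cite{PRS}.

\begin{corollary}\label{aps}
Fix $k\ge3$, $r\ge2$ and $\alpha\in[0,1]$. The least number of monochromatic $k$-term progressions in an $r$-colouring of $[N]$, divided by $N^2$, converges. So does the least number of $k$-term progressions in a subset of $[N]$ of size at least $\alpha N$, divided by $N^2$.
\end{corollary}

The outline of the proof is Green's: regularise, count in the model, and finish with a removal lemma. As in \cite{Cro,CS1,CS2}, the model is moved to a new ambient set before the last step. Two further ingredients are needed. The first is that the data which determine the counts in the model can be described by finitely many polynomial inequalities involving $N$. If these are soluble for arbitrarily large $N$, they are soluble for all large $N$ (\S\ref{sec6}). The second is a recoding which eliminates parallel forms (\S\ref{sec7}).

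We write $\E$ for an average and $\|x\|_{\R/\Z}$ for the distance from $x$ to the nearest integer. The Gowers norm $\|f\|_{U^{s+1}(I)}$ on an interval $I\subseteq\Z$ is normalised so that the constant function $1$ has norm $1$. We often use the fact that, for a bounded convex set $K\subseteq\R^D$, only $O(N^{D-1})$ lattice points lie within a bounded distance of the boundary of $NK$.

\section{A study of linear phases}\label{sec2}

This section is motivation only, and nothing later depends on it. Consider the equation $x+y+1=z$ and the sets
\[
A_j=\{n\in[N_j]:\theta_jn\in U\},
\]
where $U$ is an arc of $\R/\Z$, $N_j\to\infty$ and $\theta_j\to\theta$. After passing to a subsequence there are two cases.

In the first, $N_j\|q\theta_j\|_{\R/\Z}$ is bounded for some $q\ge1$. We may then suppose that $\theta_j=a/q+\beta_j/N_j$ with $\beta_j\to\beta$. Membership of $A_j$ is governed by $n\bmod q$ and $n/N_j$, and the frequency $a/q+\beta/N$ imitates this at any large scale $N$.

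In the second, $N_j\|q\theta_j\|_{\R/\Z}\to\infty$ for every $q\ge1$. The proportion of solutions which lie in $A_j$ then tends to
\[
\iint 1_U(u)1_U(v)1_U(u+v+\theta)\,du\,dv.
\]
At scale $N$ we may use any frequency which is close to $\theta$ and has no small multiple very near an integer.

For general systems, linear phases must be replaced by nilsequences. There are then several frequencies, and relations between their products also affect the counts. We shall not solve for the new frequencies. We only need to observe that, in both cases above, the requirements are piecewise polynomial inequalities in the frequency and in $N$.

\section{Polynomial maps into nilpotent groups}\label{sec3}

A \emph{nilmanifold} is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup. We use the standard theory of Mal'cev \cite[Chapter II]{Rag}. The exponential map identifies $G$ with its Lie algebra $\fg$, and in these coordinates the group law is polynomial. Fix a norm on $\fg$. The \emph{rational} elements of $\fg$ are the rational linear combinations of elements of $\log\Gamma$. A connected closed subgroup is \emph{rational} if its Lie algebra has a rational basis.

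A map $g:\R^D\to G$ is \emph{polynomial} if $\log g$ is a polynomial. By the degree and coefficients of $g$ we mean those of $\log g$, and $g$ is \emph{rational} if its coefficients are. A pointwise product of polynomial maps of bounded degree is polynomial of bounded degree. Its coefficients are polynomial functions of the coefficients of the factors.

We need two facts about a rational polynomial map $\gamma$. First, there is $q$ such that $\gamma(n)\Gamma$ depends only on $n\bmod q$ for $n\in\Z^D$. Indeed, $\log(\gamma(n)^{-1}\gamma(n+m))$ is a rational polynomial in $n,m$ which vanishes at $m=0$, and $\log\Gamma$ contains an additive lattice of full rank. Second, if $H$ is a rational subgroup then
\begin{equation}\label{lattice}
\Lambda=H\cap\bigcap_{\nu\in[q]^D}\gamma(\nu)\Gamma\gamma(\nu)^{-1}
\end{equation}
is a lattice in $H$ commensurable with $H\cap\Gamma$.

A \emph{rational character} of $H$ is a nonzero continuous homomorphism $\eta:H\to\R$ taking rational values on $H\cap\Gamma$. There are at most countably many. For a real polynomial $p(n)=\sum_\alpha p_\alpha n^\alpha$ and real $N\ge1$, put
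\[
\|p\|_N=\max_{\alpha\ne0}N^{|\alpha|}\|p_\alpha\|_{\R/\Z},
\]
with $\|p\|_N=0$ if $p$ is constant. We use the following form of the quantitative equidistribution theorem of Green and Tao \cite[Theorem 8.6 and erratum]{GTnil}.

\begin{proposition}\label{leibman}
Let $H/\Lambda$ be a nilmanifold, let $\Phi:H/\Lambda\to\R$ be continuous, and let $D,k\ge1$ and $\delta>0$. There are a constant $C$ and a finite set of rational characters of $H$ with the following property. If $N$ is large, $h:\R^D\to H$ is polynomial of degree at most $k$, and
\[
\Big|\E_{n\in[N]^D}\Phi(h(n)\Lambda)-\int_{H/\Lambda}\Phi\Big|\ge\delta,
\]
then $\|\eta\circ h\|_N\le C$ for some $\eta$ in this set.
\end{proposition}

To match the formulation in \cite{GTnil}, approximate $\Phi$ by a Lipschitz function, and use the filtration whose $i$th term, for $i\ge1$, is the $\lceil i/k\rceil$th term of the lower central series. The smoothness norm there uses binomial coefficients in place of monomials. Multiplying $\eta$ by a fixed integer converts one to the other.

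\section{The regularity lemma}\label{sec4}

We quote the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. We have replaced their finite list of nilmanifolds by its product, and passed to a real or imaginary part.

\begin{proposition}\label{inverse}
Let $s\ge1$ and $\delta>0$. There are an $s$-step nilmanifold $G_0/\Gamma_0$ with a Riemannian metric, and constants $L,\kappa>0$, with the following property. If $I$ is an interval and $f:I\to[-1,1]$ has $\|f\|_{U^{s+1}(I)}\ge\delta$, then there are $a\in G_0$, $x\in G_0/\Gamma_0$ and an $L$-Lipschitz function $\phi:G_0/\Gamma_0\to[-1,1]$ such that $\E_{n\in I}f(n)\phi(a^nx)\ge\kappa$.
\end{proposition}

Let $\Delta\subseteq\R^r$ be the simplex of probability vectors, with vertices $v_1,\dots,v_r$. The next statement is a weak form of the regularity lemmas of \cite{Gre,GTreg}. We include a proof because we need a model with values in $\Delta$ and with bounded coefficients. The use of a projection in the energy argument follows Trevisan, Tulsiani and Vadhan \cite{TTV}.

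\begin{lemma}[Regularity lemma]\label{regularity}
Let $r,s\ge1$ and $\delta>0$. There are a nilmanifold $G/\Gamma$ with a Riemannian metric, and a constant $B$, with the following property. For every colouring $\chi:I\to[r]$ of an interval, there are a $B$-Lipschitz map $F=(F_1,\dots,F_r):G/\Gamma\to\Delta$ and a polynomial map $g:\R\to G$, of degree at most $s$ and with coefficients of norm at most $B$, such that
\[
\|1_{\chi=c}-F_c(g(\cdot)\Gamma)\|_{U^{s+1}(I)}\le\delta\qquad(c\in[r]).
\]
\end{lemma}

\begin{proof}
Put $f(n)=v_{\chi(n)}$, and start with any constant function $u:I\to\Delta$. Suppose that $\|f_c-u_c\|_{U^{s+1}(I)}>\delta$ for some $c$. Take $\phi,a,x$ from Proposition \ref{inverse}, applied to $f_c-u_c$. Replace $u(n)$ by the point of $\Delta$ nearest to
\[
u(n)+\kappa\phi(a^nx)v_c.
\]
Projection onto $\Delta$ is $1$-Lipschitz and fixes $f(n)$. Hence $\E_{n\in I}|f(n)-u(n)|^2$ decreases by at least $2\kappa^2-\kappa^2=\kappa^2$.

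This quantity is initially at most $2$, so the process stops within $J=\lceil2/\kappa^2\rceil$ steps. The final function has the form $u(n)=F(a^ng_0\Gamma)$, where $G/\Gamma=(G_0/\Gamma_0)^J$, $a,g_0\in G$, and $F:G/\Gamma\to\Delta$ has bounded Lipschitz constant.

It remains to bound the coefficients. Let $\fg=\fg_1\supseteq\fg_2\supseteq\cdots$ be the lower central series, and put $\fg_0=\fg$. The maps
\[
y\mapsto\exp\Big(\sum_{d=0}^sy^dX_d\Big),\qquad X_d\in\fg_d,
\]
form a simply connected nilpotent Lie group $P$ under pointwise multiplication. It contains $y\mapsto a^yg_0$. The elements of $P$ which map $\Z$ into $\Gamma$ form a discrete subgroup. This subgroup contains $y\mapsto\exp(y^dX)$ for each $X\in\fg_d\cap\log\Gamma$. Its logarithms therefore span the Lie algebra of $P$, and so it is cocompact. Thus there is $g$ in a fixed compact subset of $P$ with $g(n)\Gamma=a^ng_0\Gamma$ for all $n\in\Z$.
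\end{proof}

The link with configurations is the generalised von Neumann theorem \cite[Lemma 4.4 and Proposition 7.1]{GTprimes}, which we need only for bounded functions.

\begin{proposition}\label{gvn}
Let $\psi_1,\dots,\psi_t$ be pairwise nonparallel forms on $\Z^D$, let $K$ be bounded and convex, and let $s\ge\max(1,t-2)$. Let $R$ be such that $I_N=\Z\cap[-RN,RN]$ contains $\psi_i(n)$ whenever $n\in\Z^D\cap NK$. For every $\epsilon>0$ there is $\delta>0$ such that, for large $N$,
\[
\Big|N^{-D}\sum_{n\in\Z^D\cap NK}\prod_{i=1}^tf_i(\psi_i(n))\Big|\le\epsilon
\]
whenever $f_1,\dots,f_t:I_N\to[-1,1]$ and $\min_i\|f_i\|_{U^{s+1}(I_N)}\le\delta$.
\end{proposition}

\section{The counting lemma}\label{sec5}

Throughout this section $N_j\to\infty$, and each sequence of polynomial maps has bounded degree.

\begin{definition}\label{irrational}
A sequence of polynomial maps $h_j:\R^D\to H$ is \emph{irrational in $H$ at the scales $N_j$} if $\|\eta\circ h_j\|_{N_j}\to\infty$ for every rational character $\eta$ of $H$.
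\end{definition}

The next lemma is a version of the factorisation theorem of \cite{GTnil} in which all coefficients stay bounded.

\begin{lemma}\label{factor}
Let $G/\Gamma$ be a nilmanifold, and let $g_j:\R^D\to G$ be polynomial maps with bounded coefficients. After passing to a subsequence we may write
\begin{equation}\label{fac}
g_j(n)=e_j(n/N_j)\,h_j(n)\,\gamma(n),
\end{equation}
where the three factors are polynomial and
\begin{enumerate}
\item $e_j$ converges coefficientwise to a polynomial map $e$;
\item $\gamma$ is rational and independent of $j$;
\item the $h_j$ have bounded coefficients and take values in a fixed rational subgroup $H$;
\item the $h_j$ are irrational in $H$ at the scales $N_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (1)--(3) hold with $H=G$, $h_j=g_j$, and $e_j,\gamma$ trivial. Suppose that they hold but (4) fails. Then, for some rational character $\eta$ of $H$, the quantity $\|\eta\circ h_j\|_{N_j}$ is bounded along a subsequence. The coefficients of $\eta\circ h_j$ are bounded, so
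\[
\eta(h_j(n))=u_j(n/N_j)+w_j(n),
\]
where $u_j$ has bounded real coefficients and $w_j$ has bounded integer coefficients. On a further subsequence, $u_j$ converges and $w_j=w$ is constant.

Choose a rational element $Z$ of the Lie algebra of $H$ with $\eta(\exp Z)=1$. Replace $e_j$ by $e_j\exp(u_jZ)$, replace $\gamma$ by $\exp(wZ)\gamma$, and replace $h_j$ by
\[
n\mapsto\exp(-u_j(n/N_j)Z)\,h_j(n)\,\exp(-w(n)Z).
\]
Then \eqref{fac} and (1)--(3) hold with $\ker\eta$ in place of $H$. The dimension has dropped, and (4) is vacuous for the trivial group, so the process terminates.
\end{proof}

\begin{proposition}[Counting lemma]\label{count}
Suppose that $g_j$ has a factorisation \eqref{fac} with properties \emph{(1)--(4)}. Let $\Phi:G/\Gamma\to\R$ be continuous, and let $K\subseteq\R^D$ be bounded and convex. Then
\[
N_j^{-D}\sum_{n\in\Z^D\cap N_jK}\Phi(g_j(n)\Gamma)\longrightarrow
\int_K\E_{\nu\in[q]^D}\int_{H/\Lambda}\Phi\big(e(x)z\gamma(\nu)\Gamma\big)\,dz\,dx,
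\]
where $q$ and $\Lambda$ are as in \eqref{lattice}. In particular, the limit depends only on $\Phi,K,e,H$ and $\gamma$.
\end{proposition}

\begin{proof}
Fix a cube $S\subseteq\R^D$ with sides parallel to the axes, and a residue $\nu$. We first show that the points $h_j(n)\Lambda$, for $n\in N_jS$ with $n\equiv\nu\pmod q$, become equidistributed in $H/\Lambda$.

Apart from $O(N_j^{D-1})$ points, these $n$ form a set $n_j+q[L_j]^D$, where $n_j\in\Z^D$, $|n_j|=O(N_j)$ and $L_j\asymp N_j$. Suppose that equidistribution fails. By Proposition \ref{leibman}, there is a rational character $\eta$ such that, along a subsequence,
\[
\eta(h_j(n_j+qm))=w_j(m)+u_j(m).
\]
Here $w_j$ has integer coefficients, and the coefficient of $m^\alpha$ in $u_j$ is $O(N_j^{-|\alpha|})$ for $\alpha\ne0$.

Let $k$ bound the degrees, and substitute $m=(n-n_j)/q$. The polynomial $q^kw_j((n-n_j)/q)$ has integer coefficients. Since $|n_j|=O(N_j)$, the coefficient of $n^\beta$ in $u_j((n-n_j)/q)$ is $O(N_j^{-|\beta|})$ for $\beta\ne0$. Thus $\|q^k\eta\circ h_j\|_{N_j}$ is bounded along the subsequence, contrary to (4).

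Now approximate $K$ by a union of small cubes $S$, and choose a point $x$ in each. For $n\in N_jS$ and large $j$, the element $e_j(n/N_j)$ is close to $e(x)$. As $G/\Gamma$ is compact, it follows that for $n\equiv\nu\pmod q$ the value $\Phi(g_j(n)\Gamma)$ is uniformly close to $\Phi(e(x)h_j(n)\gamma(\nu)\Gamma)$.

By \eqref{lattice}, $z\mapsto\Phi(e(x)z\gamma(\nu)\Gamma)$ is a well-defined continuous function on $H/\Lambda$. Apply the equidistribution just proved, sum over cubes and residues, and let the side of the cubes tend to zero.
\end{proof}

\section{Changing the scale}\label{sec6}

A subset of $\R^m$ is \emph{semialgebraic} if it is a finite Boolean combination of sets defined by polynomial inequalities. The Tarski--Seidenberg theorem says that a coordinate projection of a semialgebraic set is semialgebraic \cite[Theorem 2.2.1]{BCR}. A semialgebraic subset of $\R$ is a finite union of points and intervals. Consequently, \emph{if it is unbounded above then it contains all sufficiently large real numbers}.

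Fix a nilmanifold $G/\Gamma$. For each $a$ in a finite index set, fix a tuple $\Psi_a$ of $t_a$ forms on $\Z^{D_a}$, a bounded convex set $K_a$, and a continuous function $\Phi_a$ on $G^{t_a}/\Gamma^{t_a}$. For a polynomial map $g:\R\to G$ and a tuple $\Psi=(\psi_1,\dots,\psi_t)$, put $g^\Psi(n)=(g(\psi_1(n)),\dots,g(\psi_t(n)))$. Define
\[
S^a_N(g)=N^{-D_a}\sum_{n\in\Z^{D_a}\cap NK_a}\Phi_a\big(g^{\Psi_a}(n)\Gamma^{t_a}\big).
\]

\begin{proposition}\label{nilscale}
Let $N_j\to\infty$, and let $g_j:\R\to G$ be polynomial maps of bounded degree with bounded coefficients. There are numbers $\tau_a$ such that, along a subsequence, $S^a_{N_j}(g_j)\to\tau_a$ for every $a$. Moreover, there are polynomial maps $g^{(N)}:\R\to G$, one for each positive integer $N$, such that $S^a_N(g^{(N)})\to\tau_a$ for every $a$ as $N\to\infty$.
\end{proposition}

\begin{proof}
The coefficients of $g^{\Psi_a}$ are linear functions of those of $g$. We may therefore apply Lemma \ref{factor} in $G^{t_a}$ for each $a$ in turn. Along one subsequence we obtain factorisations
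\[
g_j^{\Psi_a}(n)=e_{a,j}(n/N_j)\,h_{a,j}(n)\,\gamma_a(n),
\]
with $e_{a,j}\to e_a$ and with $h_{a,j}$ irrational in a rational subgroup $H_a$. By Proposition \ref{count}, $S^a_{N_j}(g_j)$ tends to a limit $\tau_a$.

Let $k$ bound all the degrees, and let $B$ bound the coefficients of the $h_{a,j}$. Enumerate the rational characters of each $H_a$. For a positive integer $M$, let $\mathcal N_M$ be the set of real $N\ge1$ for which there exist polynomial maps $g:\R\to G$ and
\[
e'_a:\R^{D_a}\to G^{t_a},\qquad h'_a:\R^{D_a}\to H_a,
\]
all of degree at most $k$, such that for every $a$:
\begin{enumerate}
\item[(i)] $g^{\Psi_a}(n)=e'_a(n/N)\,h'_a(n)\,\gamma_a(n)$ identically in $n$;
\item[(ii)] the coefficients of $e'_a$ are within $1/M$ of those of $e_a$, and the coefficients of $h'_a$ have norm at most $B$;
\item[(iii)] $\|\eta\circ h'_a\|_N\ge M$ for each of the first $M$ rational characters $\eta$ of $H_a$, if there are any.
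\end{enumerate}

These are semialgebraic conditions on $N$ and the finitely many coefficients involved. Condition (i) is a finite system of polynomial equations in the coefficients and $1/N$, because the group law is polynomial. Condition (ii) is semialgebraic, as we may take the norms to be Euclidean. By (ii), the coefficients of $\eta\circ h'_a$ lie in a fixed bounded interval. On that interval $\|\cdot\|_{\R/\Z}$ is piecewise linear with finitely many pieces, so (iii) is semialgebraic too.

Hence $\mathcal N_M$ is a semialgebraic subset of $\R$. It contains $N_j$ for all large $j$ in our subsequence, and so it contains every sufficiently large number.

We can now choose $M(N)\to\infty$ so slowly that $N\in\mathcal N_{M(N)}$ for all large integers $N$. Let $g^{(N)}$ be a map $g$ which witnesses this. The factorisations in (i) then have properties (1)--(4) of Lemma \ref{factor} as $N$ runs through the integers, with the same $e_a$, $H_a$ and $\gamma_a$ as before. Proposition \ref{count} gives $S^a_N(g^{(N)})\to\tau_a$.
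\end{proof}

\begin{proposition}\label{finite}
Theorem \ref{scale} holds when every configuration in the family has finite complexity.
\end{proposition}

\begin{proof}
Let the configurations be $\cC_a=(\Psi_a,K_a,c_a)$. If the assertion fails, there are $\epsilon>0$, integers $N_j,N_j'\to\infty$ and colourings $\chi_j$ such that no colouring at scale $N_j'$ reproduces all the numbers $T_{N_j}(\cC_a;\chi_j)$ to within $\epsilon$.

Choose $s$ and $R$ so that Proposition \ref{gvn} applies to every $\cC_a$. Apply Lemma \ref{regularity} to $\chi_j$ on $I_{N_j}$ with a small $\delta$. This gives maps $F^{(j)}$ and $g_j$ on a nilmanifold $G/\Gamma$ which is independent of $j$. By the Arzel\`a--Ascoli theorem we may assume that $F^{(j)}$ converges uniformly to some $F:G/\Gamma\to\Delta$. Put
\[
\Phi_a(x_1,\dots,x_{t_a})=\prod_{i=1}^{t_a}F_{c_{a,i}}(x_i).
\]
Replace the indicator functions in $T_{N_j}(\cC_a;\chi_j)$ by their models, one at a time. If $\delta$ is small enough, Proposition \ref{gvn} gives
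\[
|T_{N_j}(\cC_a;\chi_j)-S^a_{N_j}(g_j)|\le\epsilon/4
\]
for all $a$ and all large $j$. By Proposition \ref{nilscale}, along a subsequence there are polynomial maps $g'_j$ with
\[
|S^a_{N'_j}(g'_j)-S^a_{N_j}(g_j)|\le\epsilon/4\qquad\text{for all }a.
\]

Colour the integers independently at random, giving $m$ the colour $c$ with probability $F_c(g_j'(m)\Gamma)$. Call the result $\chi'$, and write $N'=N'_j$ and $D=D_a$. The forms of $\Psi_a$ take distinct values at all but $O(N'^{D-1})$ lattice points of $N'K_a$. So $T_{N'}(\cC_a;\chi')$ has expectation $S^a_{N'}(g_j')+O(1/N')$. Only $O(N'^{2D-1})$ pairs of lattice points give tuples with a common entry, so its variance is $O(1/N')$.

By Chebyshev's inequality, for large $j$ some $\chi'$ satisfies
\[
|T_{N'}(\cC_a;\chi')-S^a_{N'}(g_j')|\le\epsilon/4\qquad\text{for all }a.
\]
The three estimates together contradict the choice of $\chi_j$.
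\end{proof}

\section{Parallel forms}\label{sec7}

Independent random colouring cannot reproduce a relation between the colours of $m$, $2m$ and $3m+1$. We shall instead store these colours together at one integer, and change the scale of the stored data. For this to be consistent, related integers must usually choose the same place of storage.

The next lemma is a simple form of the Rokhlin lemma for the amenable group of affine maps (compare \cite{OW}). The device of choosing the element of least random priority is Broder's \cite{Bro}.

In this section an \emph{affine map} is a map $\phi(m)=cm+d$ with $c,d\in\Z$ and $c\ne0$. It acts on $\Omega=(\Z/Q\Z)\times\R$ by
\[
\phi(u,x)=(cu+d,\,cx).
\]
Give $\Omega$ the product of the uniform probability measure and Lebesgue measure. A function on $\Omega$ is a \emph{step function} if, for each $u$, every bounded interval can be partitioned into finitely many intervals of $x$ on which it is constant.

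\begin{lemma}\label{selector}
Let $\cA$ be a finite nonempty set of affine maps, and let $R,\delta>0$. There are a modulus $Q$, finite sets $\Sigma,\Pi$ of affine maps, and step functions $\sigma:\Omega\to\Sigma$ and $\pi:\Omega\to\Pi$ such that
\begin{equation}\label{coherent}
\sigma(\alpha\omega)\circ\alpha=\pi(\omega)\qquad\text{for all }\alpha\in\cA
\end{equation}
holds for every $\omega\in(\Z/Q\Z)\times[-R,R]$ outside a set of measure at most $\delta$.
\end{lemma}

\begin{proof}
Put $\rho=\delta/(2R+2)$. Let $C$ be the set of integers $\pm\prod_pp^{i_p}$, where $p$ runs over the primes dividing a slope of a member of $\cA$, and $0\le i_p<E$. Let
\[
\Sigma=\{m\mapsto cm+d:\ c\in C,\ 0\le d<L\}.
\]
If $\alpha(m)=am+b$, then $\Sigma\circ\alpha$ consists of the maps $m\mapsto cam+cb+d$. It has the same size as $\Sigma$, and all but a proportion $O(1/E)+O_E(1/L)$ of its members lie in $\Sigma$. Choosing first $E$ and then $L$ large, we can arrange that
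\[
\Pi=\bigcup_{\alpha\in\cA}\Sigma\circ\alpha\qquad\text{and}\qquad\Pi_0=\bigcap_{\alpha\in\cA}\Sigma\circ\alpha
\]
satisfy $|\Pi_0|\ge(1-\rho)|\Pi|$.

Take $Q$ so large that distinct constant terms of members of $\Pi$ are distinct modulo $Q$. Divide $\Omega$ into cells $\{u\}\times[i\rho,(i+1)\rho)$. If $\omega=(u,x)$ and $|x|\ge\rho$, then the points $\phi\omega$, $\phi\in\Pi$, lie in different cells. Maps with different slopes are separated by the second coordinate, and maps with the same slope by the first.

Give the cells independent priorities, uniformly distributed in $[0,1]$. Let $\sigma(\omega)$ be the $\phi\in\Sigma$ for which the cell of $\phi\omega$ has least priority, with ties broken by a fixed ordering. Define $\pi(\omega)$ in the same way using $\Pi$. Both are step functions.

If $|x|\ge\rho$, then $\pi(\omega)$ is uniformly distributed in $\Pi$. When it lies in $\Pi_0$, it is almost surely the unique minimiser in each of the subsets $\Sigma\circ\alpha$, and this gives \eqref{coherent}. The expected measure of the exceptional set is therefore at most $2\rho+2R\rho=\delta$. Fix priorities for which the measure is no larger.
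\end{proof}

\begin{proof}[Proof of Theorem \ref{scale}]
In each configuration, choose a primitive linear form $\ell$ for each class of parallel forms. Every form in that class is $\alpha\circ\ell$ for an affine map $\alpha$. Let $\cA$ be the set of all maps $\alpha$ which arise. Choose $R$ so that $|\ell|\le R$ on the relevant convex set in every case. Apply Lemma \ref{selector} with a small $\delta$, and write $\omega_N(m)=(m\bmod Q,\ m/N)$.

\emph{Encoding and decoding.} Given a colouring $\xi:\Z\to[r]^\Sigma$, define $\xi^{[N]}:\Z\to[r]$ by
\[
\xi^{[N]}(m)=\xi(\phi(m))_\phi,\qquad\text{where }\phi=\sigma(\omega_N(m)).
\]
Every $\chi:\Z\to[r]$ arises in this way. Indeed, put $\xi(\phi(m))_\phi=\chi(m)$ for all $\phi\in\Sigma$ and $m\in\Z$, and fill in the remaining entries arbitrarily.

We claim that for each configuration $\cC=(\Psi,K,c)$ in the family there are configurations $\cC_1,\dots,\cC_J$ of finite complexity, with colour set $[r]^\Sigma$, such that
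\begin{equation}\label{recode}
T_N(\cC;\xi^{[N]})=\sum_{i=1}^JT_N(\cC_i;\xi)+O(\delta)+o(1)
\end{equation}
uniformly in $\xi$ as $N\to\infty$. The $\cC_i$ do not depend on $N$ or $\xi$, and the constant in $O(\delta)$ depends only on $\cC$.

\emph{Proof of the claim.} Call an integer $m$ with $|m|\le RN$ \emph{good} if $\omega=\omega_N(m)$ satisfies \eqref{coherent}, and $\sigma(\omega_N(\alpha(m)))=\sigma(\alpha\omega)$ for all $\alpha\in\cA$. The points $\omega_N(\alpha(m))$ and $\alpha\omega$ have the same first coordinate, and their second coordinates differ by $O(1/N)$. Since $\sigma$ and $\pi$ are step functions, at most $\delta N+o(N)$ of these integers $m$ fail to be good. For good $m$ we have
\begin{equation}\label{read}
\xi^{[N]}(\alpha(m))=\xi\big(\pi(\omega)(m)\big)_{\sigma(\alpha\omega)}\qquad(\alpha\in\cA).
\end{equation}

Let $\ell_1,\dots,\ell_h$ be the primitive forms chosen for $\Psi$. Each takes any given value at $O(N^{D-1})$ lattice points of $NK$. Hence all of $\ell_1(n),\dots,\ell_h(n)$ are good, except for $(O(\delta)+o(1))N^D$ lattice points $n\in NK$.

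Fix $\nu\in[Q]^D$. Cut $K$ into finitely many convex pieces $K'$ on each of which the functions
\[
x\mapsto\pi\big(\ell_v(\nu),\ell_v(x)\big)\qquad\text{and}\qquad x\mapsto\sigma\big(\alpha(\ell_v(\nu),\ell_v(x))\big)
\]
are constant, for all $v\in[h]$ and $\alpha\in\cA$. Let $\pi_v$ denote the value of the first on a given piece.

Consider a nonexceptional $n=\nu+Qn'\in NK'$. By \eqref{read}, the colours $\xi^{[N]}(\psi_i(n))$ are fixed functions of the colours which $\xi$ gives to the integers
\[
\psi'_v(n')=\pi_v\big(\ell_v(\nu+Qn')\big),\qquad v\in[h].
\]
The forms $\psi'_v$ are pairwise nonparallel. The condition $n\in NK'$ may be replaced by $n'\in N(Q^{-1}K')$ at the cost of $O(N^{D-1})$ points. Summing over $\nu$, the pieces $K'$, and the patterns of $\xi$-colours which produce $c$, we obtain \eqref{recode}.

\emph{Conclusion.} Choose $\delta$ so that the term $O(\delta)$ in \eqref{recode} is at most $\epsilon/4$ for every $\cC$ in the family. Given $\chi$ and $N$, write $\chi=\xi^{[N]}$. Apply Proposition \ref{finite} to $\xi$ and all the configurations $\cC_i$, with a tolerance so small that each sum in \eqref{recode} changes by at most $\epsilon/4$. This gives a colouring $\xi'$ at scale $N'$. Using \eqref{recode} at both scales, we see that $\chi'=(\xi')^{[N']}$ has the required property when $N$ and $N'$ are large.
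\end{proof}

\section{A question of Ruzsa}\label{sec8}

\begin{proof}[Proof of Theorem \ref{main}]
We may discard any system with no integer solution. We may also discard any system in which some unknown has the same value in every integer solution. Deleting that value destroys all its solutions, so this changes $r_\cL(N)$ by $O(1)$.

The integer solutions of each remaining system $Mx=b$ are parametrised bijectively by a tuple of forms $\Psi:\Z^D\to\Z^t$, where $D=t-\operatorname{rank}M$. Put
\[
K=\{x\in\R^D:\ 0\le\dot\psi_i(x)\le1\text{ for all }i\},\qquad\cC=(\Psi,K,(1,\dots,1)).
\]
The set $K$ is bounded because the linear part of $\Psi$ is injective. Let $\chi:\Z\to[2]$ and $A=\chi^{-1}(1)\cap[N]$. Then the number of solutions in $A^t$ is $N^DT_N(\cC;\chi)+O(N^{D-1})$. Likewise $|A|=NT_N(\cC_0;\chi)+O(1)$, where $\cC_0$ has the single form $n$, the convex set $[0,1]$ and the colour $1$.

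Fix $\kappa>0$. Choose $\delta\in(0,\kappa)$ so that Proposition \ref{removal} applies, with parameter $\kappa$, to every remaining system. Let $N,N'$ be large, and let $A\subseteq[N]$ be $\cL$-free of size $r_\cL(N)$. Apply Theorem \ref{scale} with $\epsilon=\delta/2$ to these configurations and the colouring whose first class is $A$. We obtain $A'\subseteq[N']$ with
\[
\frac{|A'|}{N'}\ge\frac{r_\cL(N)}N-\kappa,
\]
in which each system has at most $\delta N'^D$ solutions. By Proposition \ref{removal}, deleting at most $|\cL|\kappa N'$ elements makes $A'$ $\cL$-free. Therefore
\[
\frac{r_\cL(N')}{N'}\ge\frac{r_\cL(N)}N-(|\cL|+1)\kappa
\]
for all sufficiently large $N$ and $N'$. Since $\kappa$ is arbitrary, $r_\cL(N)/N$ is a Cauchy sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aps}]
Use the forms $n_1+in_2$, $0\le i<k$, and the triangle
\[
K=\{(x,y):\ x,y\ge0,\ x+(k-1)y\le1\}.
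\]
For the first assertion, apply Theorem \ref{scale} to an optimal colouring and the $r$ monochromatic configurations. It shows that the normalised minimum at scale $N'$ exceeds that at scale $N$ by an arbitrarily small amount, provided that both scales are large.

For the second, also include $\cC_0$. The new set may fall short of size $\alpha N'$ by $O(\epsilon N')$. Adding that many elements creates only $O(\epsilon N'^2)$ progressions, and the same conclusion follows.
\end{proof}

\section{Miscellaneous remarks}\label{sec9}

\emph{I. Solutions with distinct entries.} One may prefer to forbid only those solutions whose entries are distinct. Discard the systems in which two unknowns are equal in every integer solution. Each of the others has $O(N^{D-1})$ solutions in $[N]^t$ with a repeated entry. By Proposition \ref{removal}, allowing these changes the extremal size by $o(N)$. Thus Theorem \ref{main} holds in this form too. The proof also applies, with a different $K$, to the intervals $\{-N,\dots,N\}$ studied recently by Hegarty and Ognissanti \cite{HO}.

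\emph{II. The number of solution-free sets.} Let $\cL$ be one homogeneous equation in at least three variables. Green \cite{Gre} showed that $[N]$ has $2^{r_\cL(N)+o(N)}$ subsets which are $\cL$-free. By Theorem \ref{main} this number is $2^{\lambda N+o(N)}$ for a constant $\lambda=\lambda(\cL)$.

\emph{III. Relationship with other counting lemmas.} The counting lemma of Green and Tao \cite{GTreg} identifies the subgroup $H$ explicitly. Altman \cite{Alt} found that this requires a condition on the forms, known as the flag condition. We do not use that lemma. Our argument never identifies $H$, and only asks that the same $H$ be available at every large scale. This is why neither the flag condition nor the constant terms of the forms need separate treatment.

\emph{IV. Bounds.} The proof gives no rate of convergence and does not evaluate the limit. It would be interesting to obtain a reasonable bound for $N_0$ in Theorem \ref{scale}.

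\section{An infinite family with no limit}\label{sec10}

We finish by showing that Theorem \ref{main} needs $\cL$ to be finite, even for homogeneous equations in two variables. The example is modelled on one of Besicovitch \cite{Bes}. He proved that the density of the integers with a divisor in $(T,2T]$ has lower limit $0$ as $T\to\infty$.

\begin{proposition}
There is an infinite family $\cL$ of equations $(a+1)x=ay$ for which
\[
\liminf_{N\to\infty}\frac{r_\cL(N)}N\le\frac34\qquad\text{and}\qquad\limsup_{N\to\infty}\frac{r_\cL(N)}N\ge\frac78.
\]
\end{proposition}

\begin{proof}
Let $B_i$ be the set of integers with a divisor in $(T_i,2T_i]$. Choose integers $T_1<T_2<\cdots$ so that $B_i$ has density at most $2^{-i-4}$. Each $B_i$ is periodic. We can therefore make the sequence grow so quickly that $B_1\cup\dots\cup B_{j-1}$ contains at most $T_j/8$ elements of $[T_j]$.

Let $\cL$ consist of the equations $(a+1)x=ay$ with $T_i<a<2T_i$ for some $i$. In any solution, $a$ divides $x$. So $[T_j]\setminus(B_1\cup\dots\cup B_{j-1})$ is $\cL$-free, and $r_\cL(T_j)\ge7T_j/8$.

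On the other hand, $(x,y)=(a,a+1)$ is a solution. An $\cL$-free set thus contains no two consecutive integers from $(T_j,2T_j]$, and $r_\cL(2T_j)\le T_j+\lceil T_j/2\rceil$.
\end{proof}

\end{document}
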